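\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand\QQ{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\cK{{\mathcal K}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cL{{\mathcal L}}
\newcommand\fm{{\mathfrak m}}
\newcommand\Log{{\rm Log}}
\newcommand\dR{{\rm dR}}
\newcommand\step[1]{\medskip\noindent\textbf{\emph{Step #1.}}}

\begin{document}
\begin{center}
\LARGE\bf On the motives that occur in the periods\\ of primitive graphs
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\medskip
\begin{abstract}
\noindent We prove that every simple motive over $\QQ$ occurs, up to a Tate twist, in the motivic period $\int\Omega/\Psi_\Gamma^2$ of a primitively log divergent graph $\Gamma$. So the universality which Belkale and Brosnan found in the point counts of graph hypersurfaces is already present in these single convergent integrals, with no numerators, masses or regulators.
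\end{abstract}

\section*{Introduction}

The graph polynomial of a connected graph $\Gamma$ is $\Psi_\Gamma=\sum_T\prod_{e\notin T}\alpha_e$, summed over the spanning trees. The graph is primitively log divergent, or \emph{primitive}, if it has $2h_1(\Gamma)$ edges while each nonempty proper subgraph $\gamma$ has more than $2h_1(\gamma)$. Then the period
\[
P(\Gamma)=\int_\sigma\omega,\qquad \omega=\frac{\Omega}{\Psi_\Gamma^2},
\]
converges; here $\sigma$ is the positive simplex and $\Omega$ is the standard projective volume form. Bloch, Esnault and Kreimer \cite{BEK} realized it as a period of a relative cohomology group. Only a part of this group is relevant to the number. Take the submotive generated by $\omega$ and divide by its largest submotive killed by $\sigma$. The result is the \emph{minimal motive} $M(\Gamma)$, which corresponds to the representation generated by the motivic period \cite{Br2}.

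The first known periods were multiple zeta values. This led Kontsevich to conjecture that the hypersurface $\Psi_\Gamma=0$ has a polynomial number of points over finite fields. Belkale and Brosnan \cite{BB} disproved the conjecture in the strongest way: after a localization, these point counts generate those of all schemes. Explicit counterexamples were found by Doryn \cite{Do} and Schnetz \cite{Sch}, and one governed by a K3 surface by Brown and Schnetz \cite{BS}.

Point counts do not tell us what $M(\Gamma)$ is. For one graph with eight loops, Brown and Doryn \cite{BD} showed that the class of $\omega$ is not of Tate type. If arbitrary numerators are allowed, one gets a larger space of periods. It is stable under the motivic Galois group \cite{Br} and contains all single-valued multiple zeta values \cite{Po}. Panzer and Schnetz \cite{PS} remark that nothing beyond the inclusion was known about the place of the primitive periods in that space.

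In this paper we show that \emph{every simple motive over $\QQ$ is, up to a Tate twist, a subquotient of $M(\Gamma)$ for some primitive graph $\Gamma$.}

The difficulty is that a graph supplies only one form and one cycle. There is no parameter to vary and no numerator to choose. We get around this with long arcs of wheels, the graphs which \cite{Do} contrasts with its counterexample. As the lengths of the arcs vary, the periods run through the diagonal Taylor coefficients of one Mellin transform. We prove that these coefficients control the residues of the transform (Step 6). We also prove that Galois stable subspaces of a Mellin transform come, up to isogeny, from $D$-modules (Step 7). The motive itself is put in by von Staudt constructions, an idea that we take from Mn\"ev's theorem as used in \cite{BB}.

Motives are Nori motives over $\QQ$ with rational coefficients \cite{HM}, and $G$ is their Tannaka group for Betti cohomology. A motivic period is viewed as the function $g\mapsto\sigma(g\omega)$ on $G$. We use perverse motives with their six operations and weights \cite{IM,Te}. A \emph{constituent} is a simple subquotient. For a simple motive $M$, a motive is \emph{$M$-free} if no Tate twist of $M$ is a constituent of it.

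\section{Universality}

We begin with the graphs. A \emph{fan} $(h;a,b)$ of length $L\ge1$ is a path from $a$ to $b$ with $L$ new inner vertices, each of them also joined to $h$. We call $h$ the hub and $a,b$ the ends. A \emph{skeleton} is a set of vertices with a list of triples $e=(h;a,b)$. Inserting a fan of length $L_e$ at every triple gives a graph $\Gamma_L$.

Fix a simple motive $M$. Let $Y_0$ be an irreducible smooth projective variety over $\QQ$ whose cohomology is not $M$-free, of the least possible dimension $\delta$. By the weak Lefschetz theorem and duality, a twist of $M$ occurs in $H^\delta(Y_0)$. By minimality it survives on every dense open subset. Hence, if $\overline Y$ is smooth, projective and generically finite over $Y_0$, and $Y^\circ\subset\overline Y$ is dense and open, then
\begin{equation}\label{minimal}
\text{the image of }H^\delta(\overline Y)\to H^\delta(Y^\circ)\text{ is not $M$-free.}
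\end{equation}
Write $\QQ(Y_0)=\QQ(y_1,\dots,y_{\delta+1})$ with nonzero $y_i$, the first $\delta$ of them algebraically independent. Write their irreducible relation as $Q_+(y)=Q_-(y)$, where $Q_\pm$ are nonzero and have nonnegative integer coefficients.

To describe the skeleton, place each vertex $v$ at a point $x_v\in\CC^4$, and put $x_{ab}^2=(x_a-x_b)^2$. We identify $\CC^4$ with the set of lines in $\PP^3$ that miss a fixed line $\infty$. Two lines meet exactly when $x_{ab}^2=0$; see \cite{HMPS} for this dictionary. Some vertices below come with \emph{prescribed incidences}. These are not part of the graph. They single out a subvariety of the configuration space, to be used in Step 2.

Start with the base $g_1,\dots,g_4$ and the five fans
\[
(g_1;g_2,g_3),\ (g_2;g_3,g_4),\ (g_3;g_4,g_1),\ (g_4;g_1,g_2),\ (g_1;g_2,g_4).
\]
To \emph{add $h$ with ends} $(a,b;a',b')$, four distinct earlier vertices, is to add the vertex $h$ and the fans $(h;a,b)$ and $(h;a',b')$.

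\begin{enumerate}
\item Add $g_5,g_6,g_7,\ell_1$, each with ends $(g_1,g_2;g_3,g_4)$. Add $\ell_2$ with ends $(\ell_1,g_1;g_2,g_3)$, prescribed to meet $\ell_1$. Let $\Pi$ be the plane of $\ell_1$ and $\ell_2$.

\item Ruler constructions in $\Pi$ are carried out by three kinds of vertices.
\begin{itemize}
\item A \emph{free line} has ends $(\ell_1,\ell_2;g_1,g_2)$. It is prescribed to meet $\ell_1,\ell_2$, as a generic line of $\Pi$.
\item A \emph{marker} of the common point of two distinct constructed lines $\ell,\ell'\subset\Pi$ has ends $(\ell,\ell';g_1,g_2)$. It is prescribed to meet $\ell,\ell'$, as a generic line of $\PP^3$ through that point.
\item The \emph{join} of two distinct points with markers $a,b$ has ends $(\ell_1,\ell_2;a,b)$. It is prescribed to meet all four, as the line through the two points.
\end{itemize}
Construct two generic points $A,B\in\Pi$, their markers $a,b$ and their join. Add free lines $h_0,\dots,h_{\delta+1}$, for which we use the ends $(\ell_1,\ell_2;a,b)$. Give $AB$ the coordinate with $A=0$, $B=\infty$ and $h_0\cap AB=1$, and call $y_i$ the coordinate of $h_i\cap AB$. Construct the points $Q_\pm(y)$ of $AB$ by von Staudt's addition and multiplication. With generic auxiliary lines, every step is nondegenerate for all finite values of the $y_i$. Let $h^*$ be a marker of $Q_-(y)$, and let $a^*$ be the join of $Q_+(y)$ with a generic point. So $a^*$ meets $h^*$ exactly when $Q_+(y)=Q_-(y)$.

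\item List as $\{v_j,v_j'\}$, $1\le j\le J$, all pairs of the vertices so far that contain one of $g_1,\dots,g_5$. Let the first three pairs avoid $g_6,g_7$, and let the last avoid $h^*$. Put $c_{-1}=g_6$ and $c_0=g_7$. For $j=1,\dots,J$ add $c_j$ with ends $(c_{j-1},v_j;c_{j-2},v_j')$.

\item Add the \emph{closing fan} $(h^*;a^*,c_J)$.
\end{enumerate}
If the skeleton has $n$ vertices, it has $r=2n-2$ fans.

\begin{theorem}\label{main}
All the graphs $\Gamma_L$ are primitive, and for some $L$ a Tate twist of $M$ is a constituent of $M(\Gamma_L)$.
\end{theorem}

After checking primitivity, we assume that every $M(\Gamma_L)$ is $M$-free and derive a contradiction. The proof takes eight steps.

\step{1} A fan $(h;a,b)$ has two \emph{sides}, $ha$ and $hb$. We count sides with multiplicity; there are $4n-4$ in all.

\begin{lemma}\label{count}
A proper subset $S$ of the skeleton with $|S|\ge2$ contains at most $4|S|-5$ sides. Every $\Gamma_L$ is primitive.
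\end{lemma}
\begin{proof}
Ignore the closing fan at first. Any $i\ge2$ base vertices contain at most $4i-6$ sides, and each later vertex has four sides leading to distinct earlier vertices. If $S$ has at most one base vertex, its first two vertices span at most one side. So $S$ contains at most $4|S|-6$ sides, with equality only if $S$ contains the ends of each of its non-base vertices. If both closing sides lie in $S$, then $c_J\in S$, and equality would force $S$ to be the whole skeleton. This proves the bound. In particular $S$ contains at most $2|S|-3$ triples.

The graph $\Gamma_L$ has $V$ vertices and $2V-2$ edges. We must show that a proper subset of $V'\ge2$ vertices spans at most $2V'-3$ edges. The inner vertices of a fan contribute at most two edges each, with one extra edge if the whole fan is present. This settles the subsets with at least two skeleton vertices. The other subsets span outerplanar graphs, for which the bound is standard.
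\end{proof}

\step{2} Let $C$ be the configuration space of the skeleton modulo translations, dilations and ${\rm SO}(4)$. Its dimension is $d=4n-11$. For a fan $e=(h;a,b)$ put
\[
x=x_a-x_h,\qquad x'=x_b-x_h,\qquad \lambda=x^2/x'^2,
\]
and let $z,\bar z$ be the roots of the quadratic polynomial $(px-x')^2$ in $p$. Then
\begin{equation}\label{roots}
z\bar z=1/\lambda,\qquad x^2(1-z)(1-\bar z)=x_{ab}^2 .
\end{equation}
Let $Z$ be a component of the cover of $C$ obtained by choosing a root for every fan. It is geometrically irreducible, since the discriminants are irreducible polynomials and any two of them are equal or nonproportional. Let $T=\mathbb G_m^{2r}$ have the coordinates $(p_e,q_e)$, and define
\[
f\colon Z\dashrightarrow T,\qquad p_e=z_e,\quad q_e=1/\bar z_e .
\]
By (\ref{roots}), the base is determined by its five fans, and each later vertex by its two fans up to finitely many choices. So $f$ is generically finite. We call the closures of the $f(Z)$, and their images under any of the exchanges $p_e\leftrightarrow q_e$, the \emph{shape varieties}. A reflection of $\CC^4$ induces an involution of $Z$ that preserves $f$.

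\begin{proposition}\label{rigid}
The map $f$ has degree two onto its image, and a shape variety has trivial stabilizer in $T$.
\end{proposition}
\begin{proof}
Take two generic points of $Z$ whose images differ by a constant $\zeta\in T$. We show that $\zeta=1$ and that the two configurations are similar.

Consider $h=c_j$, with ends $(a,b;a',b')$ and roots $z,\bar z,w,\bar w$. Let $\Bbbk$ be the algebraic closure of the field generated by the coordinates of the earlier fans. The earlier vertices of both configurations are defined over $\Bbbk$, and the four roots are independent over it. Put $\eta=(1-z)(1-\bar z)$ and $\eta'=(1-w)(1-\bar w)$. The squared distances from $h$ to its ends, together with $1$, are proportional to
\begin{equation}\label{P4}
\bigl(x_{ab}^2\eta' : x_{ab}^2z\bar z\eta' : x_{a'b'}^2\eta : x_{a'b'}^2w\bar w\eta : \eta\eta'\bigr).
\end{equation}
They determine $h$ up to the reflection in the hyperplane through its ends. So if $o$ is an earlier vertex that is not an end, $x_{ho}^2$ generates a quadratic extension of $\Bbbk(z,\bar z,w,\bar w)$.

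The branch divisor $\Delta$ of this extension is the pullback under (\ref{P4}) of a nonsingular quadric in $\PP^4$, namely the dual of the Cayley--Menger form of the ends. The pullback is reduced, because (\ref{P4}) is \'etale away from $z=\bar z$, $w=\bar w$ and $\eta\eta'=0$, and these divisors are not in $\Delta$. Now $\Delta$ contains the surface $z=w=1$, but no other surface $z=\alpha$, $w=\alpha'$ with nonzero constants. Indeed, if $\alpha,\alpha'\ne1$ the surface maps onto a plane, and a nonsingular quadric threefold contains no plane. If exactly one constant is $1$, the surface maps onto a coordinate line, which is not on the quadric because the ends are generic.

Suppose that the two values of $x_{ho}^2$ agree up to a factor in $\Bbbk$. Then $\zeta$ carries one branch divisor to the other, so $\zeta=1$ on both fans of $h$. The two branch divisors now coincide. Comparing the dual quadrics, we see that the two quadruples of ends are similar. The distances from $h$ to its ends scale by the same factor.

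The supposition holds for $c_J$, with $o=h^*$, by the closing fan. If it holds for $c_{j+1}$, it holds for $c_j$, because the ends of $c_{j+1}$ include $c_j$ and a vertex that is not an end of $c_j$. All the scale factors agree, since the distance from $c_j$ to $c_{j-1}$ enters two consecutive steps. Rescale so that they are $1$.

Now every vertex of (1) and (2) has the same distances to $g_1,\dots,g_5$ in both configurations, so we may assume that these vertices coincide. Then $c_1,\dots,c_{J-1}$ coincide in turn, each being determined by five distances. So does $c_J$, since reflecting it would change the closing ratio $\lambda$ by a nonconstant factor. The roots of each fan therefore agree up to order. As $z/\bar z$ is not constant, $\zeta=1$.
\end{proof}

It follows that the logarithmic Gauss map, from the conormal bundle of a shape variety to ${\rm Lie}(T)^\vee$, is dominant. Otherwise its general fibres would have positive dimension, and they are affine linear in logarithmic coordinates because the conormal bundle is Lagrangian. The Zariski closure of the exponential of an affine space is a coset of a subtorus. As there are countably many subtori, one of them would stabilize the variety.

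\begin{proposition}\label{flag}
The field $\QQ(Z)$ has a valuation with value group $\ZZ^{d-\delta}$, ordered lexicographically, which has the following properties.
\begin{enumerate}
\item[(a)] Its residue field is a finite extension of $\QQ(Y_0)$.
\item[(b)] The values of the monomials on $T$ have rank $d-\delta$, and the residues of the monomials of value zero have transcendence degree $\delta$.
\item[(c)] It is not fixed by the reflection.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y\subset C$ be the irreducible subvariety on which the prescribed incidences hold as described, and $a^*$ meets $h^*$. The group ${\rm PGL}(\Pi)$ moves the ruler construction, so at the generic point of $Y$ the points $\ell_1\cap\ell_2$ and $\infty\cap\Pi$ lie on none of its lines. Hence the incidences of each vertex are transversal conditions on that vertex. Together with $x_{h^*a^*}^2$ they are local coordinates normal to $Y$. Set these coordinates to zero one at a time, going from the last vertex to the first and ending with $x_{h^*a^*}^2$. This defines a valuation $v$. Extend it to $\QQ(Z)$.

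Suppose that $h$ is prescribed to meet both ends of a fan $(h;a,b)$. Since $x_{ab}^2$ depends only on earlier vertices, its value is infinitely smaller than those of $x^2$ and $x'^2$. The roots then have the values $v(x'^2)-v(x_{ab}^2)$ and $v(x_{ab}^2)-v(x^2)$. For the first fan of $\ell_2$ and for the closing fan, $\lambda$ is a unit times the relevant local coordinate. So the values of the monomials form a triangular system of full rank.

On $Y$, each vertex is determined up to finitely many choices by the earlier vertices and by the residues of those of its roots that are units. For a free line or a marker, the second fan gives two independent affine coordinates on its plane of possible positions. For $\ell_2$ one also uses the unit root of the first fan. For $c_j$ the ends remain affinely independent, and the two ends of a fan do not meet. Thus the monomials of value zero generate a subfield of finite index in the residue field.

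Among these monomials are the $y_i$. Indeed, $y_i$ is the quotient of the ratios $\lambda$ of the fans $(h_i;a,b)$ and $(h_0;a,b)$. So the residue field contains $\QQ(Y_0)$. Complete $y_1,\dots,y_\delta$ to a transcendence basis by further monomials, and refine $v$ by sending these to zero one at a time. The refinement is trivial on $\QQ(Y_0)$, which gives (a) and (b).

Finally, a reflection exchanges the two families of null planes. It turns the coplanar lines $\ell_1,\ell_2,h_0$ into concurrent ones. Each family is stable under ${\rm Gal}(\overline\QQ/\QQ)$, since a sum of four squares has discriminant $1$. So the reflection does not fix $Y$.
\end{proof}

\step{3} We recall Mellin transforms. Write $t$ for the coordinates on $T$, $s$ for the dual variables, and $u=2\pi is$. Let $\Lambda=\QQ[[u]]$, with maximal ideal $\fm$ and fraction field $K$. Let $\Log$ be the pro-unipotent motivic local system on $T$ with fibre $\Lambda$ and monodromy $e^u$. The group $G$ acts on each $u_i$ as on $\QQ(1)$. For a perverse motive $\cK$ on $T$ put
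\[
H(\cK)=\varprojlim_N H^0(T,\cK\otimes\Log/\fm^N),\qquad V(\cK)=H(\cK)\otimes_\Lambda K .
\]
We use the following standard facts \cite{GL,LS,LMW}.
\begin{enumerate}
\item[(M1)] The functor $H$ is exact, $H(\cK)$ is finitely generated, and $H(\cK)/\fm=H^0(T,\cK)$. The functor $V$ turns convolution into tensor product. It kills sheaves that are equivariant under a one-parameter subgroup. Its dimension is the Euler characteristic.
\item[(M2)] $V$ has a Betti form $V_B$ over $\QQ(e^u)$, dual to compact twisted cycles.
\item[(M3)] $V_\CC$ has a de Rham form $V_\dR=\Gamma(T,\cK)\otimes_{\CC[s]}\CC(s)$. Here $\cK$ denotes the $D$-module and $s$ acts as $-t\partial_t$. The coordinates of an element of $V_\dR$ in a basis of $V_B$, its \emph{periods}, are meromorphic in $s$. Multiplication by $t^j$ shifts them by $j$.
\item[(M4)] The localization of $\Gamma(T,\cK)$ at $s=0$ is finitely generated, with completion $H(\cK)_\CC$.
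\end{enumerate}
For the direct image of a normal crossing pair, (M4) is seen on the logarithmic de Rham complex, and it passes to subquotients.

The algebra dual to $\mathcal O(G)_\CC$ acts on all these spaces. Let $I$ be its two-sided ideal that annihilates the $M$-free motives. A motive is $M$-free exactly when $I$ kills it, and $I$ is invariant under Tate twists.

On a dense open subset of $f(Z)$, the direct image $f_*\QQ$ is the sum of two local systems of rank one. Their intersection complexes, with their Tate twists and their images under the exchanges $p_e\leftrightarrow q_e$, will be called the \emph{main sheaves}.

\begin{proposition}\label{mainsheaf}
Let $\cP$ be a main sheaf. Then $I\,V(\cP)\neq0$. For every $k\ge1$, the only subspaces of $V_\dR(\cP)$ stable under the monomials $t^{kj}$, $j\in\ZZ^{2r}$, are $0$ and the whole space.
\end{proposition}
\begin{proof}
By Proposition \ref{rigid}, the map $t\mapsto t^k$ is birational on the support of $\cP$. So the direct image of $\cP$ is a simple $D$-module, which gives the second statement.

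The Euler characteristic is a combination, with positive coefficients, of the degrees of the Gauss maps of the components of the characteristic cycle \cite{FK}. Hence $V(\cP)\ne0$. The $\CC[s]$-torsion of $\Gamma(T,\cP)$ is a proper $D$-submodule, so it is zero. By (M4), $H(\cP)$ is torsion free. It is therefore enough to show that its quotient $H^0(T,\cP)$ is not $M$-free.

The valuation of Proposition \ref{flag} gives a flag $Z=Z_0,Z_1,\dots,Z_{d-\delta}$, each member being a divisor on a model of the preceding one. Let $T_i$ be the torus whose characters are the monomials that are units along the first $i$ steps. By (b), $T_{i+1}$ is the boundary of a partial compactification $\mathbb A^1\times T_{i+1}$ of $T_i$, and $Z_i\dashrightarrow T_i$ is generically finite. By (c), the valuation splits in the double cover $f$. So we may regard the flag as a flag for $f(Z)$, along which the local system of $\cP$ is unramified. Its restrictions $\cL_i$ have rank one, and the last is trivial.

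We construct perverse motives $\cQ_i$ on $T_i$, starting with $\cQ_0=\cP$. Each will have a map to the direct image of $\cL_i(-i)$ from an open part of the $i$-th member of the flag, surjective at the generic point. Let $j$ be the inclusion of $T_i$ in $\mathbb A^1\times T_{i+1}$. The residue along the next member maps $j_*\cQ_i$ to the direct image of $\cL_{i+1}(-i-1)$ from a small affine open set. This map is surjective at the generic point, since the cokernel of the previous map has smaller support and $j_*$ is exact. Let $\cQ_{i+1}$ be its image. By Artin vanishing, $H^0$ is right exact on perverse sheaves over an affine variety. So $H^0(T_i,\cQ_i)\to H^0(T_{i+1},\cQ_{i+1})$ is onto.

Up to a twist, the last $\cQ_i$ lies between the intersection complex and the full direct image of the constant sheaf on a variety $Y^\circ$, generically finite over $Y_0$. The image of its $H^0$ in $H^\delta(Y^\circ)$ thus contains the image of the cohomology of a smooth compactification. We conclude by (\ref{minimal}).
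\end{proof}

\step{4} We now write the periods of all the $\Gamma_L$ as Taylor coefficients of one function. This has to be done for motivic periods, so we first fix the rules.

Consider an absolutely convergent integral of a semialgebraic top form $\omega$ over a semialgebraic set $\Sigma$, both defined over $\QQ$. Pass to the Zariski closure of the graph of $\omega$ and resolve, as in \cite{BB2}. We get a smooth projective $X$ on which $\omega$ is rational, with a normal crossing divisor that contains its zeros and poles. We may assume that $\Sigma$ is locally a union of orthants, meeting only real components. Let $B$ be the union of the components that meet $\overline\Sigma$, and $A$ the union of the others. Convergence means that all the poles are in $A$. So we get a motivic period of $H^{\dim X}(X\setminus A,B\setminus A)$.

Two such models are dominated by a third. By functoriality the motivic period does not depend on the model, and for $P(\Gamma)$ it is that of \cite{BEK}. For the same reason it is additive and invariant under semialgebraic changes of variables. It is multiplicative by the K\"unneth formula. A variable in which the integrand is positive and has a semialgebraic primitive may be integrated out: take the primitive as a new variable. A power $\log^Lp$ stands for the integral of $\prod dt_i/t_i$ over a simplex. We write $\doteq$ for equality of motivic periods up to a nonzero rational multiple of a power of $\pi^2$. Such a factor only produces a Tate twist.

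Put one vertex of a primitive graph at the origin. Integrate $(1+\sum w_{ab}x_{ab}^2)^{-R}$, with $R$ large, over all other positions in $\RR^4$ and all edge weights $w_{ab}>0$, modulo scaling. Diagonalizing the quadratic form in the positions gives the period, with $\alpha=1/w$. Substituting $w_{ab}\to w_{ab}/x_{ab}^2$ gives the position space integral. Thus
\[
P(\Gamma)\doteq\int\frac{\prod d^4x_v}{\prod_{\rm edges} x_{ab}^2},
\]
taken modulo translations, dilations and rotations.

Next we integrate the inner vertices of a fan, by the Gegenbauer expansion. The result is a form of the ladder formula of \cite{UD}. Let $U_{m-1}(\cos\theta)=\sin m\theta/\sin\theta$, and consider on $S^3$ the Poisson kernel
\[
\Theta_\tau(\theta)=\frac{\sinh\tau}{2(\cosh\tau-\cos\theta)^2}=\sum_{m\ge1}m\,e^{-m\tau}U_{m-1}(\cos\theta).
\]
If $x,x'$ make the angle $\theta$ and $\varrho=\log(|x|/|x'|)$, then
\begin{equation}\label{poisson}
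\frac1{(x-x')^2}=\frac1{|x||x'|}\int_{|\varrho|}^\infty\Theta_\tau(\theta)\,d\tau,
\qquad \Theta_\tau*\Theta_{\tau'}=2\pi^2\,\Theta_{\tau+\tau'} .
\end{equation}
Both identities follow from our rules. The first has an algebraic primitive in $e^\tau$. For the second, combine the two denominators with a parameter $\beta>0$. This gives $\int_{S^3}(W_0-W\cdot y)^{-4}dy$, with $(W_0,W)$ linear in $\beta$. A Lorentz boost followed by averaging over $y\mapsto-y$ turns it into $2\pi^2W_0(W_0^2-W^2)^{-5/2}$. The remaining integrand is a quadratic in $\beta$ divided by the power $5/2$ of a quadratic, and has an algebraic primitive.

Apply the first identity to the $L+1$ edges of the path, and the second to the $L$ inner vertices. Each edge now carries two variables $e^{-(\tau_i\pm\varrho_i)}$ in $(0,1)$. Let $p$ and $q$ be their products over the first $L$ edges, and integrate out the last $\tau$. The fan becomes
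\begin{equation}\label{fan}
\doteq\int_0^1\!\!\int_0^1\kappa(p,q)\,(\log p\,\log q)^{L-1}\frac{dp}p\frac{dq}q,
\qquad
\kappa=\begin{cases}p/(px-x')^2,&p\lambda<q,\\ q/(x-qx')^2,&p\lambda>q.\end{cases}
\end{equation}
Write $s_e,s_e'$ for the variables dual to $p_e,q_e$, and put
\[
F(s)=\int\prod_v d^4x_v\prod_e\int_0^1\!\!\int_0^1\bigl(\kappa_e(p_e,q_e)+\kappa_e(q_e,p_e)\bigr)\,p_e^{s_e}q_e^{s_e'}\,\frac{dp_e}{p_e}\frac{dq_e}{q_e},
\]
where the outer integral is over the Euclidean part of $C$. It converges near $s=0$, because $\Gamma_{(1,\dots,1)}$ is primitive. The coefficient of the \emph{diagonal} monomial $\prod(s_es_e')^{L_e-1}$ is $\doteq P(\Gamma_L)$.

The function $F$ is a sum of $4^r$ integrals of rational forms. For each, choose a model $(X,A,B)$ whose divisor contains the zeros and poles of the $p_e,q_e$. The relative cohomology of the simplex that defines $\log^L p$ is a twist of $\Log/\fm^{L+1}$. So the motivic Taylor coefficients of $F$ are, up to twists, the coefficients of the series $\sigma(g\omega)$. Here $\omega$ is the class of the integrand in the sum of the groups
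\begin{equation}\label{conv}
\varprojlim_N H^{\dim X}(X\setminus A,\,B\setminus A;\,\Log/\fm^N),
\end{equation}
and $\sigma$ is integration against $t^s$; compare \cite{BDu}.

The Hodge filtration $F^i$ of (\ref{conv}) is computed by the logarithmic complex $\sum_\alpha s^\alpha\Omega^{\ge i+|\alpha|}$, which is polynomial in $s$. Consequently,
\begin{equation}\label{poly}
\text{an element that is homogeneous for Deligne's bigrading is algebraic.}
\end{equation}
More precisely, it is represented by forms that are polynomial in $s$, and its integral against $t^s$ converges for ${\rm Re}\,s\ge0$.

Remove from $X\setminus A$ the zeros and poles of the $p_e,q_e$. Take the constant sheaf there, extended by zero along $B$ and shifted to be perverse. Let $\cK$ be the sum, over the $4^r$ models, of the zeroth perverse direct images on $T$. The group (\ref{conv}) maps to $H(\cK)$, and this map is an isomorphism over $K$. Statement (\ref{poly}) holds in $H(\cK)$ for the same reason.

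For a component $E$ of $B$ let $\ell_E(s)$ be the order of $t^s$ along $E$. Multiplied by the product of the nonzero factors $1-e^{2\pi i\ell_E(s)}$, the chain $\Sigma$ becomes a compact twisted cycle. So $\sigma$ is a linear form on $V_B(\cK)$. Its value on a homogeneous element becomes entire after multiplication by that product.

Our assumption on the $M(\Gamma_L)$ now reads:
\begin{equation}\label{assume}
\text{for all $\gamma\in I$, the diagonal coefficients of $F_\gamma=\sigma(\gamma\omega)$ vanish.}
\end{equation}
Each $F_\gamma$ is a power series, invariant under every exchange $s_e\leftrightarrow s_e'$.

\step{5} We need to know the constituents of $\cK$. Call a closed subset of $T$ \emph{small} if it has dimension less than $d$ or lies in a hyperplane $p_e=1$ or $q_e=1$.

\begin{proposition}\label{constituents}
The models can be chosen so that each constituent of $\cK$ is a main sheaf, or has small support, or is killed by $V$.
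\end{proposition}
\begin{proof}
By symmetry, consider the integral with the kernel $p/(px-x')^2$ on $p\lambda<q$ for every fan. Let $T^\circ$ be the complement of the hyperplanes $p_e=1$, $q_e=1$. Choose a smooth projective model $\overline C$ on which all the maps $(x^2:x\cdot x':x'^2)$ are morphisms. Then $(px-x')^2=0$ defines a divisor in $\overline C\times T^\circ$ that contains no line in the direction of $p$.

This divisor avoids $\overline\Sigma$, since $|p/z|^2=p^2\lambda\le pq<1$ there. The boundaries $q=p\lambda$ are smooth and transversal. All other zeros, poles and boundaries come from $\overline C$, where we may assume normal crossings. So no blow-up is needed near $\overline\Sigma$ over $T^\circ$, and $\cK|_{T^\circ}$ comes from a perverse sheaf on $\overline C\times T^\circ$ by the proper projection.

Fix $e$. Off $(p_ex-x')^2=0$, that sheaf is the restriction of one that is equivariant under the common scaling of $p_e,q_e$. Off $q_e=p_e\lambda_e$, the same is true for the scaling of $q_e$. So each of its constituents is equivariant, unless it is supported where both equations hold for all $e$. This locus is quasi-finite over $\overline C$. Its components of dimension $d$ are the varieties $Z$, with $p=z$ and $q=1/\bar z$. At their generic points the divisors cross normally, so the constituents with such support are twists of the intersection complex of the constant sheaf. Their direct images consist of main sheaves and sheaves with smaller support.
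\end{proof}

\step{6} Put $m_e=-(s_e+s_e')$ and $\nu_e=(s_e-s_e')/2$. We show that the diagonal coefficients control the residues along the hyperplanes $m_e=1,2,\dots$

\begin{proposition}\label{residues}
Let $\gamma\in I$ end with a projector onto a piece of Deligne's bigrading, so that $\gamma\omega$ is homogeneous. Then $F_\gamma$ has at most simple poles along these hyperplanes, and its iterated residue vanishes at every $m\in\ZZ_{>0}^r$.
\end{proposition}
\begin{proof}
First we locate the poles. The series $F_\gamma$ depends only on the motivic Taylor coefficients of $F$. So we may cut the domain into pieces and use other models. Fix $e$, cut along $p_e=q_e$, and use the coordinates $\xi=\max(p_e,q_e)$ and $\rho=\min(p_e,q_e)/\xi$. Cut again at $\xi=1/2$.

On $\xi>1/2$, no form $\ell_E$ involves both $s_e$ and $s_e'$. On $\xi<1/2$, the domain is the product of an interval with a set independent of $\xi$. The factor $1/((1-p/z)(1-p/\bar z))$ is regular and bounded above and below there, since $|p/z|\le\xi$; the other three kernels are alike. So we can take a model that is a product with the $\xi$-line near $\overline\Sigma$. Its only form $\ell_E$ involving both variables is $s_e+s_e'$, from $\xi=0$.

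Hence every polar hyperplane of $F_\gamma$ is either a simple pole $m_e\in\ZZ_{>0}$, or involves at most one of $s_e,s_e'$.

Expand $F_\gamma$ in all pairs of variables but the first, and let $\phi(s,s')$ be a diagonal coefficient. It is symmetric and holomorphic at $0$. It has simple poles on the lines $s+s'=-m$, with residue functions $R_m$. Its other poles lie on lines $s=c$ and $s'=c$, with $c$ in finitely many arithmetic progressions. By (\ref{assume}),
\[
\oint_{|s|=|w|^{1/2}}\phi(s,w/s)\,\frac{ds}s=0\qquad\text{for small $w$.}
\]
Given a bound for $|w|$, move the contour to a large circle in a gap between the poles. The integral over that circle is holomorphic in $w$. The residues at the poles $s=c$ are meromorphic in $w$. For each $m$ we also pick up the residue $R_m(s_-,s_+)/(s_--s_+)$, where $s_\pm(w)$ are the roots of $s^2+ms+w$ and $s_-(0)=-m$.

Continue $w$ once around $m^2/4$. Only this last term changes. Since $R_m$ is symmetric, it changes sign. So $R_m=0$.

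Thus the residue of $F_\gamma$ along $m_1=m$, at a generic fixed $\nu_1$, has vanishing diagonal coefficients in the remaining variables. It is again holomorphic at $0$, with poles of the same kind. Repeat the argument for each fan.
\end{proof}

\step{7} The Taylor expansion at $s=0$ has no obvious relation to the shifts of $s$. Here we show that Galois stable subspaces nevertheless respect them.

\begin{lemma}\label{real}
Let $\mathcal G$ be a perverse sheaf on $T$ with real coefficients, constructible for a stratification defined over $\overline\QQ$. Suppose that the periods of $v\in V_\dR(\mathcal G)$ are real for real $u$. Then they are rational functions of the $u_i$ and of finitely many $e^{\alpha u_i}$, with $e^{2\pi i\alpha}$ algebraic.
\end{lemma}
\begin{proof}
Let first $T=\mathbb G_m$. After multiplication by a real polynomial in $u$, the element $v$ is a section. The dual of $V_B$ is spanned over $\RR(e^u)$ by thimbles: take a vanishing cycle at a singular point $a$, and carry it along a path from $a$ to $0$. The period $\phi(s)$ of $v$ over a thimble is the Mellin transform of a function on that path, plus a term $a^s\cdot(\text{polynomial})$ from the endpoint. The function has a convergent expansion in the $t^\alpha\log^jt$ at $0$. So $\phi$ is holomorphic far to the right, and its poles are given by the terms of this expansion.

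Reality means that $\phi(-\bar s)=\overline{\phi(s)}$. So $\phi$ is also holomorphic far to the left, and the expansion is finite. Therefore $\phi(s)$ is $a^s$ times a rational function. Consequently $\psi(t)\beta(s)v=0$ for some nonzero polynomials $\beta$ and $\psi$, the roots of $\psi$ being singular points.

In general, fix $i$ and give the other variables generic purely imaginary values. They define a real local system. Twist by it and push forward to the $i$-th factor. The singular points lie in a fixed finite set of algebraic numbers, and the first case applies. By Baire's theorem, the degrees of $\psi$ and $\beta$ are bounded on a Zariski dense set of values. So a relation $\psi_i(t_i)\beta_i(s)v=0$ holds identically, with $0\ne\beta_i\in\CC[s]$. Then $\prod\beta_i\cdot v$ is killed by a power of each $\psi_i$. It generates a $D$-module with finite support, whose periods have the required form.
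\end{proof}

\begin{proposition}\label{stable}
Let $S\subset V(\cK)$ be a $G$-stable $K$-subspace. Then $S_\CC$ is spanned by a subspace $S_\dR\subset V_\dR(\cK)$. For some $k\ge1$, it is also defined over $\CC(u,e^{u/k})$ with respect to a basis of $V_B(\cK)$.
\end{proposition}
\begin{proof}
The preimage of $S$ in $H(\cK)$ is a limit of submotives, so it is generated by homogeneous elements. The first statement follows from (\ref{poly}).

Let $\iota$ be the complex conjugation of Betti coefficients. Let $F_\infty\in G(\QQ)$ be the real Frobenius, which sends $u$ to $-u$. The antilinear involution $\iota F_\infty$ preserves Deligne's bigrading. So $S_\CC$ has a basis of homogeneous elements fixed by it. Let $v$ be their exterior product, and let $\phi_i(u)$ be its periods, the Pl\"ucker coordinates of $S$.

The line through $v$ is $G$-stable, so $F_\infty v=g(u)v$. From $F_\infty^2=1$ we get $g(u)g(-u)=1$. Since $\iota v=F_\infty v=g(u)v$, all the products $\phi_i(u)\phi_j(-u)$ are real for real $u$. They are the periods of one element of $V_\dR(\mathcal G)$, where $\mathcal G$ is a convolution of copies of $\cK$ and of its image under $t\mapsto t^{-1}$. By Lemma \ref{real}, the ratios $\phi_i/\phi_j$ lie in a field
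\[
E_A=\CC(u_i,\ e^{\alpha u_i}:\alpha\in A).
\]
Here $A\subset\CC$ is a finitely generated group containing $1$, and all $e^{2\pi i\alpha}$ are algebraic. Write $A\cap\QQ=\frac1k\ZZ$.

By the Gelfond--Schneider theorem, the irrational elements of $\QQ A$ are transcendental. So some automorphism $\epsilon$ of $\CC$ has $\QQ A\cap\epsilon(\QQ A)=\QQ$. As $S$ is defined over $K$, the ratios $\phi_i/\phi_j$ are fixed when $\epsilon$ acts on the coefficients of power series in $u$. Hence they lie in $E_A\cap E_{\epsilon A}$. Exponentials with $\QQ$-independent exponents are algebraically independent over $\CC(u)$, so this intersection is $\CC(u,e^{u/k})$.
\end{proof}

Let $S\subset V(\cK)$ be the $G$-stable subspace generated by $\omega$, and put $S'=IS$. Both are defined over $K$, because $\omega$ is rational for de Rham cohomology. Choose one $k$ for both. Let $\widetilde S$ and $\widetilde S'$ be the sums of the shifts $t^{kj}S_\dR$ and $t^{kj}S'_\dR$.

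Call a differential operator on $T$ \emph{admissible} if it is a product of nonzero polynomials $\beta(s)$ and of Laurent polynomials $\psi(t^k)$ that vanish identically on no shape variety. Since the Gauss maps are dominant, the principal symbol of such an operator is nonzero at the generic point of the conormal bundle of every shape variety.

\begin{corollary}\label{operator}
For each $v\in\widetilde S$ there is an admissible $D$ with $Dv\in\widetilde S'$.
\end{corollary}
\begin{proof}
In the Betti description of $S$, replace $u$ by a parameter $w$ and keep $e^{u/k}$. Call the result $S^w$. For $w=u+2\pi ikj$ it is the shift $t^{kj}S_\dR$. Its Pl\"ucker ratios in a de Rham basis are rational in $w$, with coefficients meromorphic in $s$. They are rational in $s$ for a Zariski dense set of values of $w-u$. So they are rational in $(w,s)$.

For a generic constant $w$, then, $S^w$ is a subspace of $V_\dR(\cK)$. It is stable under all $t^{kj}$, because its Betti description is periodic. The $S^w$ have the same sum as the shifts, namely $\widetilde S$. The same holds for $S'^w\subset S^w$ and $\widetilde S'$.

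A composition series of $\cK$ filters $V(\cK)$ by subspaces defined over $\QQ(e^u)$. Since $u$ and $e^{u/k}$ are algebraically independent, $S^w$ and $S$ have graded pieces of the same dimensions, and so do $S'^w$ and $S'$.

Consider a piece $V(\cP)$ with $\cP$ a main sheaf. By Proposition \ref{mainsheaf}, each of $S$ and $S'$ induces there either $0$ or everything. The ideal $I$ kills $S/S'$ but not $V(\cP)$. So they induce the same subspace, and $S^w/S'^w$ has no part in this piece.

By Proposition \ref{constituents}, all other nonzero pieces come from sheaves with small support. An element of such a piece is killed by some admissible $\psi(t^k)\beta(s)$. Finally, $\widetilde S/\widetilde S'$ is a quotient of a finite sum of modules $S^w/S'^w$. Working down the filtration gives $D$.
\end{proof}

\step{8} We can now finish the proof. The space $S'_\dR$ is spanned by homogeneous elements $\gamma\omega$ with $\gamma\in I$, and $\sigma$ is compatible with shifts. By Proposition \ref{residues}, for each $v\in\widetilde S'$ there is a polynomial $\beta\ne0$ such that the iterated residues of $\beta\sigma(v)$ vanish as soon as all the $m_e$ are large. Apply Corollary \ref{operator} to
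\[
\omega'=\omega\cdot\prod_e s_es_e'/m_e\in S_\dR .
\]
We get an admissible $D$ such that $\sigma(D\omega')$ has zero iterated residues for all large $m$.

These residues can be computed. By (\ref{fan}),
\[
\kappa(p,q)=\frac1{|x||x'|}\sum_{m\ge1}\min\bigl(p\sqrt\lambda,\ q/\sqrt\lambda\bigr)^m\,U_{m-1}(\cos\theta).
\]
Set $p=\rho q$. The $m$-th term gives the pole at $s+s'=-m$, and its integral against $\rho^s\,d\rho/\rho$ is $\lambda^{-\nu}m/(ss')$ for $-m<{\rm Re}\,s<0$. So the iterated residue of $\sigma(\omega')$ is
\begin{equation}\label{R}
R(m,\nu)=\int\prod_vd^4x_v\prod_e\frac{(\lambda_e^{\nu_e}+\lambda_e^{-\nu_e})\,U_{m_e-1}(\cos\theta_e)}{|x_e||x_e'|} .
\end{equation}
Each side has the weight $1/|x|$ here. By Lemma \ref{count} and the usual power counting, (\ref{R}) converges for ${\rm Re}\,\nu$ near $0$. This also justifies the computation: the parts $\rho<1$ and $\rho>1$ converge when the exponent of the smaller of $p,q$ has real part at least $-m/2$, and this region contains the original domain of $F$.

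Consider the real form $T_\RR=\{q_e=1/\overline{p_e}\}\cong(\CC^*)^r$ of $T$. On it, $p^sq^{s'}=|p|^{2\nu}e^{-im\arg p}$. So (\ref{R}), extended to be odd in each $m_e$, is the Fourier--Laplace transform of a distribution $\mu$ on $T_\RR$, odd in each $\arg p_e$. Where all $\arg p_e\in(0,\pi)$, this distribution is a nonzero constant times a positive measure. That measure is the symmetrized image of the Euclidean configurations, divided by $\prod\sin\theta_e$. Near a generic point of its support it is thus a nonvanishing smooth density on a real $d$-dimensional piece of a shape variety. Since $d<2r$, the wave front set of $\mu$ contains the whole conormal bundle of this piece.

We have shown that $DR=0$ for all large $m$, where $D$ acts as a difference operator on the meromorphic continuation of $R$ in $\nu$. Only finitely many shifts occur. By resolution of singularities there is a polynomial $\beta_0(\nu)$, independent of $m$, that removes the poles of $R$ in a strip containing all of them. In that strip $\beta_0R$ has polynomial growth, so it is the transform of the corresponding derivative of $\mu$. Multiply $D$ on the left by the shifts of $\beta_0$. It stays admissible, and now all the Fourier coefficients of $D\mu$ with all $m_e$ large vanish.

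Hence the wave front set of $D\mu$ misses the open cone where all $m_e>0$. By elliptic regularity, the principal symbol of $D$ vanishes on the part of the wave front set of $\mu$ in this cone.

The Gauss map is dominant, so a generic real conormal covector has all $m_e\ne0$. The reflections $\arg p_e\mapsto-\arg p_e$ preserve the wave front set of $\mu$ and permute the shape varieties. So the cone contains a nonempty open set of real conormal covectors of some shape variety. This set is Zariski dense in the complex conormal bundle. The symbol of an admissible operator cannot vanish on it. This contradiction proves Theorem \ref{main}. \qed

\section{Results}

\begin{corollary}\label{tannaka}
The motives $M(\Gamma)$ of primitive graphs, together with $\QQ(1)$, generate a Tannakian category that contains all semisimple motives over $\QQ$. An element of $G$ that acts trivially on $\QQ(1)$ and on every $M(\Gamma)$ lies in the unipotent radical.
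\end{corollary}

Both statements are immediate from Theorem \ref{main}. Taking for $M$ an Artin motive, the first cohomology of an elliptic curve, or a simple summand of the motive of a newform, we get the next one.

\begin{corollary}
Up to a Tate twist, every irreducible rational Artin representation of ${\rm Gal}(\overline\QQ/\QQ)$, every elliptic curve over $\QQ$ and every newform of weight at least two occurs in the motivic period of some primitive graph. For every prime $p$, some $M(\Gamma)$ is ramified at $p$.
\end{corollary}

So no enlargement of the multiple zeta values by a restricted list of geometries can describe these periods. Let $\mathcal C$ be a Tannakian subcategory of motives, closed under subquotients, that contains $\QQ(1)$ and omits some simple motive. Then the motivic period of some primitive graph is not a period of $\mathcal C$. If the period map for Nori motives is injective, as the period conjecture predicts, the same is true of the real number $P(\Gamma)$.

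The theorem has limits. The hubs of $\Gamma_L$ have large valence, so the graphs are not in $\phi^4$ theory. Our argument needs about two fans per skeleton vertex, and it leaves the $\phi^4$ case open. The skeleton is explicit, but we get no bound for $L$ or for the Tate twist. Some twist is necessary, since Brown's small graphs principle \cite{Br} restricts the constituents of low weight. Finally, the method detects constituents and says nothing about the extensions between them.

\section{Example}

The wheel with $N$ spokes is a single fan of length $L=N-1$ whose ends have been identified. It gives a check on the computation of Step 4. Keep the constants in (\ref{poisson}), and integrate all variables except the total $\tau$. With the notation used there, the fan equals
\[
\frac{\pi^{2L}}{|x||x'|\,L!^2}\int_{|\varrho|}^\infty(\tau^2-\varrho^2)^L\,\Theta_\tau(\theta)\,d\tau .
\]
For the wheel we set $x=x'$ and $|x|=1$, and divide by $\pi^2$ for each inner vertex. Since $\Theta_\tau(0)=\sum m^2e^{-m\tau}$, we obtain
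\[
P(WS_N)=\frac{(2L)!}{L!^2}\sum_{m\ge1}\frac1{m^{2L-1}}=\binom{2N-2}{N-1}\zeta(2N-3),
\]
the well-known value.

Here the shape of the fan is the single point $z=\bar z=1$, so there is no room for any geometry. This fits with the polynomial point count of the wheels in \cite{Do}. Theorem \ref{main} shows that the same arcs, once their shapes are linked through a skeleton, produce every simple motive.

\end{document}
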